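\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\overline{\mathcal{K}}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Int}{\mathrm{Int}\,}
\newcommand{\im}{\mathrm{Im}\,}

\title[Graph cocycles and long embeddings]{Non-trivalent graph cocycles and the rational homotopy of spaces of long embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define configuration space integrals for long embeddings $\R^j\to\R^n$, and for string links, which form a cochain map on the hairy graph complex itself, without correction terms.
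We prove that they compute all rational homotopy groups of degree at least two when $n\ge5$ is odd and $n/2-1\le j\le n-3$, or $n\ge8$ is even and $n/2-1\le j\le n-4$.
Thus every non-zero graph cohomology class in these degrees has a non-zero integral, whatever its loop order and the valences of its vertices.
\end{abstract}

\maketitle

\section{Introduction}

Two methods relate spaces of long embeddings $\R^j\to\R^n$ to graphs.
One is embedding calculus.
With it G.~Arone and V.~Turchin \cite{AT} for $n\ge 2j+2$, and B.~Fresse, Turchin and T.~Willwacher \cite{FTW} for $n-j\ge3$, identified the rational homotopy groups with the homology of the \emph{hairy graph complex}.
This identification does not say how to evaluate a graph on a given family of embeddings.

The other method is the configuration space integral.
For $j=1$, A.~Cattaneo, P.~Cotta-Ramusino and R.~Longoni \cite{CCL} showed that trivalent cocycles have non-zero integrals, and K.~Sakai \cite{S08} did so for a non-trivalent one.
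For $j\ge2$, trees and one-loop graphs were treated in \cite{Bott,CR,S10,SW}.
With more loops, hidden faces obstruct the cochain map property.
L.~Yoshioka \cite{Yo} overcame this by enlarging the complex with iterated integrals, and D.~Irikura \cite{Ir} has non-triviality results in codimension two and in higher loop orders.
To our knowledge, the classes detected so far for $j\ge2$ all come from trivalent hairy graphs.

The difficulty with other graphs is to find cycles.
For disc bundles, B.~Botvinnik and T.~Watanabe \cite{BW} build cycles from graphs with higher valent vertices, provided the dimension is large compared with the excess of valence.
Here we obtain cycles for all hairy graphs in a fixed dimension.
Let $\K$ be the space of long embeddings $\coprod_{i\in I}\R^{j_i}\to\R^n$ modulo immersions, and let $\G$ be the corresponding hairy graph complex.

\begin{thm}[notation as in \S\ref{csi}]\label{main}
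Let $n\ge5$ be odd or $n\ge8$ even.
Suppose that $n/2-1\le j_i\le n-3$ for all $i$, and that $j_i\ne n-3$ if $n$ is even.
Then for every $r\ge2$ the configuration space integral gives an isomorphism
\[
 Z:\pi_r(\K)\otimes\R\xrightarrow{\ \cong\ }H_r(\G).
\]
\end{thm}

Concatenation makes $\K$ an $H$-space. The theorem therefore has the following consequence.

\begin{cor}
Under the same assumptions, every graph cocycle of degree at least two that is not a coboundary has a non-zero integral in the cohomology of the universal cover of the base component of $\K$.
The integrals of a basis of the graph cohomology in these degrees freely generate that cohomology as a graded commutative algebra.\qed
\end{cor}

The theorem includes codimension three for odd $n$, far outside the range of \cite{AT}.
Our integrals are taken over the complement of the embedding, with a linking form on each hair.
They differ in this respect from those of \cite{Yo}.
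From embedding calculus we use only the dimensions of the homotopy groups \cite{FTW}.

The proof is an induction on the degree and the loop order.
Cutting an edge replaces a loop by two hairs, and a suitable inclusion of handlebodies joins these hairs again.
A non-trivalent cycle cannot in general be cut in a single step.
We show that it can be cut up to coherent homotopy, and we lift this statement to families of manifolds.

Propagators adapted to handlebodies go back to G.~Kuperberg, D.~Thurston \cite{KT} and C.~Lescop \cite{Le}, and in high dimensions to Watanabe \cite{Wa}.
The use of many handles to kill graph classes was suggested by the work of M.~Felder, F.~Naef and Willwacher \cite{FNW}.

Section \ref{spaces} introduces the spaces, some cycles, and a diagram of handlebodies.
Section \ref{csi} constructs the integrals.
Section \ref{eval} proves Theorem \ref{main} and ends with a comment on the cases left open.

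\section{The space of long embeddings and handlebodies}\label{spaces}

\subsection{The space of long embeddings}

Throughout, $n\ge5$ is odd or $n\ge8$ is even, and
\[
 a:=\lfloor (n-1)/2\rfloor,\qquad b:=n-1-a .
\]
An integer $k$ is \emph{admissible} if $n-2a<k\le b$, and \emph{small} if in addition $k<a$.
Both $a$ and $b$ are admissible.
The hypothesis of Theorem \ref{main} says that each $k_i:=n-1-j_i$ is admissible.

Fix disjoint parallel planes $\R^{j_i}\subset\R^n$, $i\in I$.
The space $\K$ consists of the embeddings of their union which are standard outside a disc, together with a regular homotopy to the standard one.

\begin{definition}
A \emph{handlebody} of type $(k_i)_{i\in I}$, with all $k_i$ admissible, is the boundary connected sum $H=\natural_i\,S^{k_i}\times D^{n-k_i}$ with a framing homotopic to the Euclidean one.
We write $\B(H)$ for the classifying space of framed $H$-bundles that are trivialized near the boundary.\qed
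\end{definition}

We regard $H$ as the complement in $D^n$ of a tubular neighborhood of the planes.

\begin{lem}\label{split}
For $r\ge2$ we have $\pi_r\B(H)=\pi_r\K\oplus\pi_r\B(D^n)$.
The first summand is given by taking complements, and the second by any disc in $H$.
\end{lem}

\begin{proof}
Gluing the tubular neighborhood back in gives a map $\B(H)\to\B(D^n)$, and a disc in $H$ gives a section.
By isotopy extension, the base component of the fiber is that of the space of embeddings of the tubular neighborhood with a homotopy of the derivative to the identity.
By Smale--Hirsch theory this space is equivalent to $\K$.
\end{proof}

\subsection{Some cycles}\label{cycles}

Suppose $I=\{0,\dots,h-1\}$ with $h\ge3$ and $k_0$ maximal, and suppose that
\[
 r:=\sum_i(k_i-1)-(n-3)\ge2 .
\]
Write the planes as $\R^{j_0}\times P_i$, where $P_i\subset\R^{n-j_0}$ and $P_0$ is a point.
The complement of $\bigcup_{i\ge1}P_i$ is equivalent to $\bigvee_{i\ge1}S^{k_i}$.

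An iterated Whitehead product $w$ containing each of these spheres once has degree $r+j_0$.
Represent it by a map from $\R^r\times\R^{j_0}$ to that complement, equal to $P_0$ outside a compact set.
Replace the $0$-th plane by the graph of this map.
Scaling the map to a constant gives a regular homotopy, so we obtain a class $\alpha(w)\in\pi_r\K$.

\subsection{A diagram of handlebodies}\label{diagram}

Fix a type $(k_i)_{i\in I}$ and $N\ge0$.
Let $M$ be the interior of the boundary connected sum of a handlebody of this type with $N$ copies of $S^{a+1}\times S^b\setminus\Int D^n$.
It is a regular neighborhood of
\[
 K=\bigvee_{i\in I}S^{k_i}\vee\bigvee_{l=1}^N(S_l\vee S'_l),\qquad S_l=S^{a+1},\quad S'_l=S^b .
\]
Frame $M$ so that the framing is standard near each $S^{k_i}$ and each $S'_l$.
Divide $S_l$ into hemispheres $D_l^1,D_l^2$ along an equator $E_l$ through the wedge point.

Let $P=\{0,1,2\}^N$, partially ordered by $0<1$ and $0<2$.
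For $s\in P$, let $K_s\subset K$ consist of all the $S^{k_i}$ and $S_l'$, together with $E_l$ if $s_l=0$ and $D_l^{s_l}$ if $s_l\neq0$.
A regular neighborhood of $K_s$ is a handlebody whose handles are indexed by
\[
 I_s=I\sqcup\{q_1,\dots,q_N\}\sqcup\{p_l\mid s_l=0\},\qquad k_{q_l}=b,\quad k_{p_l}=a .
\]
Here the framing near $E_l$ is standard because it extends over a hemisphere.

Given $V$, choose thin regular neighborhoods $H_s^0\subset\dots\subset H_s^{V+2}=:H_s$ of $K_s$.
We take them increasing in $s$, each contained in the interior of the next, and product-like in the handles indexed by $I$.
Choose also a smooth homotopy $\rho_u:M\to M$ with
\begin{equation}\label{rho}
 \rho_0=\mathrm{id},\qquad\rho_1(M)\subset K,\qquad\rho_u(H^t_s)\subset\Int H_s^{t+1}.
\end{equation}
For example, triangulate so that $K$ and all the $K_s$ are full subcomplexes.
Take superlevel sets of the simplicial functions that are $1$ on $K_s$ and $0$ on the other vertices.
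The linear retraction to $K$ does not decrease these functions, and it remains only to smooth.

\section{Configuration space integral}\label{csi}

\subsection{Graph complex}

\begin{definition}
A \emph{graph} is connected and has at least one vertex and at least one \emph{hair}, that is, a half-edge colored by an element of $I$.
Multiple edges and loops are allowed.
Every vertex has valence at least three, hairs included.
Vertices, edges and hairs of color $i$ have degrees $-n$, $n-1$ and $k_i$ respectively.
They are reordered by the Koszul rule, and reversing an edge gives the sign $(-1)^n$.

Let $\D=\D(I)$ be the real span of the graphs, with the differential $\delta$ that contracts non-loop edges.
Let $\G=\G(I)$ be the dual chain complex. It is also spanned by graphs, and its differential splits vertices.\qed
\end{definition}

The \emph{loop order} $g$ of a graph is its first Betti number, and its \emph{defect} is $m=\sum_v(\mathrm{val}(v)-3)$.
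Its degree is
\begin{equation}\label{degree}
 (n-3)(g-1)+m+\sum_{\text{hairs}}(k_i-1).
\end{equation}
So $\G$ is finite-dimensional in each degree, and it splits according to the loop order and the number of hairs of each color.
We write $F^g$ for the part of loop order at least $g$.

\begin{thm}[{\cite[Corollary 1.3]{FTW}}]\label{FTW}
For $r\ge2$ we have $\dim\pi_r(\K)\otimes\R=\dim H_r(\G)$.\qed
\end{thm}

The complex of \cite{FTW} also contains lines without vertices.
They span a direct summand in degrees $k_i+k_{i'}-(n-1)\le1$.

The next bound is known in various forms. We prove it by the arguments with an external vertex from \cite{LV,SeW}.

\begin{lem}\label{defect}
The homology of $\G$ has defect $0$ in loop order $0$, and defect at most $g-1$ in loop order $g\ge1$.
\end{lem}

\begin{proof}
The first statement is the Koszulness of the Lie operad.
For the second, we may give all hairs different colors and take coinvariants afterwards.
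Regard the free end of one hair as a special vertex $*$.
Let $A$ be the larger complex in which $*$ may have any valence $u\ge1$, and in which the differential also splits ordinary vertices off $*$.

Suppose $g\ge1$.
Moving all half-edges at $*$ to a new vertex is a bijection from the graphs with $u\ge2$ to those with $u=1$.
Hence $A$ is acyclic.

Filter $A$ by the number $c$ of pieces obtained on deleting $*$, and let $A'$ be the subcomplex $c=1$.
For $c\ge2$ the graded part is a symmetric product of smaller complexes of the form $A'$, one of which has positive loop order.
By induction on the sum of $g$ and the number of hairs, $A'$ is acyclic for $g\ge1$.

Now filter $A'$ by $u$. The part $u=1$ is the complex we want.
For $u\ge2$ the graded part consists of hairy graphs of loop order $g-u+1$, and of a single loop at $*$, which matters only for $g=1$ and $m=0$.
A class with $u=1$ and defect $m$ must be hit by a class with $u\ge2$ and one ordinary vertex fewer.
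The latter has defect $m-u+2$.
By induction on $g$ we get $m-u+2\le\max(g-u,0)$.
Since $u\le g+1$, this gives $m\le g-1$.
\end{proof}

\subsection{Propagators}

For a framed manifold $X$, let $C_v(X)$ be the Fulton--MacPherson configuration space of $v$ points.
A \emph{propagator} is an $(n-1)$-form $\omega$ on $C_2(X)$ with $\omega(y,x)=(-1)^n\omega(x,y)$.
It is required to restrict on the sphere bundle over the diagonal to $vol_{S^{n-1}}+\eta$, for some form $\eta$ on $X$.
We do not assume that it is closed.

Away from the diagonal, we say that a form has \emph{$y$-degree at least $a$} if all its components have degree at least $a$ in the second point.
For forms $\alpha,\beta$ on $X$ put
\[
 \alpha\cdot\beta:=\alpha(x)\beta(y)+(-1)^n\alpha(y)\beta(x).
\]

\emph{Layers} in a handlebody $H$ are submanifolds $H^0\subset\dots\subset H^{V+1}\subset H$, each of which differs from the next by a collar.
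If $H\subset X$, a propagator on $X$ is \emph{adapted} to the layers if it has $y$-degree at least $a$ near
\[
 R=\bigcup_{t\le V}H^t\times\overline{X\setminus H^{t+1}} .
\]
The \emph{standard form} of the $i$-th handle $D^{k_i}\times D^{n-k_i}$ is the pull-back of a fixed unit bump form on $\Int D^{k_i}$.
The product of any two standard forms is zero.

\begin{definition}
A \emph{background} on $H$ consists of
\begin{enumerate}
\item layers;
\item closed $k_i$-forms $\lambda_i$ representing a basis of $\tilde H^*(H)$, with $\lambda_i$ standard whenever $k_i$ is small;
\item a closed adapted propagator $\omega$.\qed
\end{enumerate}
\end{definition}

We construct backgrounds on all the $H_s$ of \S\ref{diagram} at once.
The case $N=0$ shows that every handlebody has one.

On $M$, let $\lambda_i$ be standard for $i\in I$.
Let $\lambda_{q_l}$ be a Thom form of $S_l$, supported very close to $S_l$.
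Let $\nu_l^1,\nu_l^2$ be Thom forms of the cocores of $D_l^1,D_l^2$, both with integral one over $S_l$.
We take $\nu_l^1$ to vanish on $H_s$ unless $s_l=1$, and $\nu_l^2$ to vanish on $H_s$ unless $s_l=2$.
Choose $\lambda_{p_l}$ with
\[
 d\lambda_{p_l}=\nu_l^1-\nu_l^2 .
\]

\begin{lem}\label{exist}
For a suitable choice of the signs of the $\lambda_{q_l}$, there is a propagator $\omega_0$ on $M$ that is adapted to the layers of every $H_s$ and satisfies $d\omega_0=\kappa:=\sum_l\nu_l^2\cdot\lambda_{q_l}$.
\end{lem}

\begin{proof}
The intersection form of $M$ shows that $\pm\kappa$ represents the class of the diagonal.
So some propagator $\omega$ has $d\omega=\kappa$.
Let $R$ be the union of the sets above over all $s$.

We first arrange that the pull-back of $\omega$ by $\rho_1\times\mathrm{id}$ has $y$-degree at least $a$ near $R$.
Its $x$-degree is at most $\dim K\le a+1$, so there is nothing to do for even $n$.

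For odd $n$ we must remove the component $\theta$ of bidegree $(a+1,a-1)$ of $\omega|_{S_l\times M}$, outside a small neighborhood of the diagonal.
The form $\sigma(y)=\int_{x\in S_l}\omega$ satisfies $d\sigma=\pm\lambda_{q_l}$, so it is closed away from $S_l$.
The restriction $H^{a-1}(M)\to H^{a-1}(M\setminus S_l)$ is onto, because the Thom class $[\lambda_{q_l}]$ is non-zero.
Hence, after adding $\nu_l^2\cdot\beta$ to $\omega$ for a closed form $\beta$, we have $\sigma=0$ away from $S_l$.

For each $y$, the form $\theta(\,\cdot\,,y)$ is now exact on the complement in $S_l$ of a small ball about $y$.
A partition of unity in $y$ gives a form $\zeta$ of bidegree $(a,a-1)$ with $d_x\zeta=\theta$ there.
Extend $\zeta$ to $M\times M$, symmetrize it, and subtract its differential from $\omega$.
The transposed terms do not affect $\theta$.

In either parity, let $\zeta'$ be the result of applying to $\omega$ the homotopy operator of $\rho$ in the variable $x$.
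It is defined near $R$ by \eqref{rho}.
Since $\kappa$ has $y$-degree at least $a$, the homotopy formula shows that $\omega-d\zeta'$ does too, near $R$.

Let $\xi$ be the part of $\zeta'$ of $y$-degree less than $a$, cut off outside a neighborhood of $R$.
Let $\xi^T$ be its transpose.
Then $d\xi^T$ has $x$-degree at most $a$, hence $y$-degree at least $b\ge a$.
So $\omega_0=\omega-d\xi-(-1)^nd\xi^T$ is as required.
\end{proof}

For $s\in P$ put $\omega_s=\omega_0+\sum_{s_l=2}\lambda_{p_l}\cdot\lambda_{q_l}$.
It is adapted as well, and
\begin{equation}\label{domega}
 d\omega_s=\sum_{s_l\ne2}\nu^2_l\cdot\lambda_{q_l}+\sum_{s_l=2}\nu^1_l\cdot\lambda_{q_l}.
\end{equation}
So $\omega_s$ and the $\lambda_i$ with $i\in I_s$ restrict to a background on $H_s$.

\begin{definition}\label{family}
Let $H\subset X$. Suppose given forms $\lambda_i$ and an adapted propagator $\omega$ on $X$, restricting to a background on $H$.
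Suppose that either $\omega$ is closed or we are in the situation \eqref{domega}.

A \emph{family} over a manifold $B$ is a framed $X$-bundle, trivialized outside a compact subset of $\Int H^0$.
It is equipped with forms $\lambda_i$ on the total space and a propagator $\omega$ on the fiberwise $C_2$, subject to the following conditions.
\begin{enumerate}
\item They agree with the given forms wherever all points lie outside that compact subset.
\item The propagator has $y$-degree at least $a$ for $x\in H^0$ and $y\notin H^1$.
\item Each $d\lambda_i$ is the given form, and $d\omega$ is zero or is given by \eqref{domega}, respectively.
\end{enumerate}
Families over simplices form a pointed simplicial set $\F(H\subset X)$.
We write $\F(H)$ when $X=H$.\qed
\end{definition}

\begin{lem}\label{choices}
The forgetful map $\F(H\subset X)\to\B(H)$ is an isomorphism on $\pi_r$ for $r\ge2$.
\end{lem}

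\begin{proof}
Forms extend from a horn to the simplex, and the relative Poincar\'e lemma corrects their differentials.
So the map is a Kan fibration, and it suffices to show that the components of its fiber are contractible.

The choices of $\lambda_i$ form a torsor under the cocycles of $\Omega_c^*(\Int H^0)$.
Their homotopy groups are $H_c^{k_i-e}(\Int H^0)$, $e\ge1$.
These vanish, since $H_c^*(\Int H^0)$ begins in degree $n-b=a+1\ge k_i$.

Given the $\lambda_i$, the choices of $\omega$ have homotopy groups contained in $H^{n-1-e}(\mathcal C)$.
Here $\mathcal C$ is the complex of forms on $C_2(X)$ with the following three properties.
They are pulled back from the diagonal on the sphere bundle.
They vanish when both points lie outside a compact subset of $\Int H^0$.
They satisfy (2) and its transpose.

By the Poincar\'e lemma near the diagonal, we may replace $\mathcal C$ by its subcomplex of smooth forms on $X\times X$.
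This subcomplex is $\mathcal C_1+\mathcal C_2$, where $\mathcal C_1$ is defined by compact support in $x\in\Int H^0$ and $\mathcal C_2$ is its transpose.
The K\"unneth formula in $x$ gives
\[
 H^*(\mathcal C_1)=H_c^*(\Int H^0)\otimes H^*(\Omega'),\qquad
 H^*(\mathcal C_1\cap\mathcal C_2)=H_c^*(\Int H^0)^{\otimes2},
\]
where $\Omega'$ consists of the forms on $X$ whose components of degree less than $a$ vanish outside $H^1$.
In degrees less than $a$ we have $H^*(\Omega')=H^*_c(\Int H^1)=0$.
By the Mayer--Vietoris sequence, $H^*(\mathcal C)$ vanishes below degree $2a+1$, and $2a+1\ge n-1$.
\end{proof}

\subsection{Configuration space integrals}

Take a family and a graph $\Gamma$ with $v\le V$ vertices.
Let $\theta_\Gamma$ be the product of $\omega$ over the non-loop edges, $\eta$ over the loops, and $\lambda_i$ over the hairs of color $i$.
It is a form on the fiberwise $C_v(X)$.

\begin{lem}\label{local}
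The form $\theta_\Gamma$ vanishes at every configuration having a point outside $H^{V+1}$.
\end{lem}

\begin{proof}
For some $t\le V$, no point lies in $H^{t+1}\setminus H^t$.
Let $\Gamma'$ be a component of the subgraph spanned by the vertices outside $H^{t+1}$.
Its \emph{flags} are its hairs and the edges joining it to vertices in $H^t$.

The edges and hairs of $\Gamma'$ carry the given forms on $X$, which do not involve the base.
Each edge leaving $\Gamma'$ has degree at least $a$ in its outer end.
Assign degree $d_f=a$ to such a flag, and degree $d_f=k_i$ to a hair of color $i$.
As in \eqref{degree}, the degree of $\theta_\Gamma$ in the vertices of $\Gamma'$ exceeds their total dimension by at least
\begin{equation}\label{count}
 (n-3)(g'-1)+\sum_f(d_f-1),
\end{equation}
where $g'$ is the loop order of $\Gamma'$.
This is positive if $g'\ge1$.

Suppose $\Gamma'$ is a tree.
If some vertex carries two small hairs, their product is zero.
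Otherwise, looking at the leaves of $\Gamma'$, we find at least three flags, two of which have $d_f\ge a$.
Every flag has $d_f>n-2a$, so \eqref{count} is greater than
\[
 -(n-3)+2(a-1)+(n-2a-1)=0 .\qedhere
\]
\end{proof}

The fiber integral $I(\Gamma)\in\Omega^*(B)$ of $\theta_\Gamma$ therefore converges, and it depends only on the restriction of the family to $H$.
At the base point it vanishes, by the same count applied to $\Gamma$ itself.

\begin{thm}\label{cochain}
We have $dI(\Gamma)=I(\delta\Gamma)$.
\end{thm}

\begin{proof}
On $H$ all the forms are closed.
By Lemma \ref{local}, only collisions contribute to Stokes' formula.
On the face where a set $A$ of vertices collides, the edges within $A$ carry $vol_{S^{n-1}}+\eta$.
The fiber integral is thus a sum of integrals of products of Gauss forms over the configurations of $A$ in $\R^n$, modulo translation and scaling.
For $|A|\ge3$ these are zero by Kontsevich's vanishing lemma \cite{Ko,LV}.
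For $|A|=2$ exactly one edge must contribute $vol_{S^{n-1}}$, and these faces give $I(\delta\Gamma)$.
\end{proof}

When working in degree $r$, we take $V$ at least as large as the number of vertices of any graph of degree at most $r+1$.
We then discard the graphs with more than $V$ vertices, which does not change the homology in degrees up to $r$.
Integration over spheres and Lemma \ref{choices} define
\[
 Z:\pi_r\B(H)\otimes\R\longrightarrow H_r(\G).
\]
Its restriction to $\pi_r(\K)\otimes\R$ is the map of Theorem \ref{main}.
We will prove the theorem for every background.

Let $G(I)$ be the simplicial set of cochain maps $\D(I)\to\Omega^*(\Delta^\bullet)$, so that $\pi_rG(I)=H_r(\G(I))$.
The integrals define a pointed map $\F(H\subset X)\to G(I)$.

Suppose we replace $\omega$ by $\omega+\lambda_p\cdot\lambda_q$, where $k_p=a$ and $k_q=b$.
Then $I(\Gamma)$ is replaced by a sum over all ways of cutting some edges of $\Gamma$ into a $p$-hair and a $q$-hair.
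Each term is the product of the integrals of the resulting components.
This operation is a pointed \emph{polynomial map} of the spaces $G$.
On homotopy groups it acts by its linear part, which joins $p$-hairs to $q$-hairs within a connected graph.
Each joining raises the loop order by one.

\subsection{Change of handlebody}

\begin{lem}\label{nested}
Let $H$ and $H'$ be handlebodies with backgrounds, with $V$ sufficiently large for $H$.
Let $e:H\to\Int H'^0$ be an embedding that preserves the framings up to homotopy.
Suppose that $e^*\lambda'_i$ is cohomologous to $\sum_jc_{ij}\lambda_j$, and is equal to it when $k_i'$ is small.
Then $Z'\circ e_*=\phi\circ Z$, where $\phi$ is the sum of the recoloring $j\mapsto\sum_ic_{ij}\,i$ and of terms that raise the loop order.
\end{lem}

\begin{proof}
We move the base point of $\F(H')$ along a path, which does not change $Z'$.
First make the framings agree on $H$.
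Then change the non-small $\lambda'_i$ by exact forms supported in $\Int H'^0$, so that $\lambda_i'|_H=\sum_jc_{ij}\lambda_j$.

The form $\omega'|_H-\omega$ defines a class in $H^{n-1}(H\times H)$.
So after a change of $\omega'$ by an exact form supported near $H\times H$, we have
\[
 \omega'|_H=\omega+\sum\ell_{jj'}\,\lambda_j\cdot\lambda_{j'},\qquad k_j=a,\quad k_{j'}=b .
\]

Next we adapt $\omega'$ to the layers of $H$ inside $H'$, as in the last step of Lemma \ref{exist}.
For the homotopy we shrink the collars of $H$ and then retract $H^0$ to its spine, which has dimension at most $b$.
Use a cut-off supported close to $R$.
The form $\xi$ then vanishes for $y\in H$ and for $y\notin H'^1$, because the degree condition already holds there along the whole homotopy.
So this modification is allowed by Definition \ref{family}, and it does not change $\omega'$ on $H\times H$.

We now have a space $\F(H\subset H')$.
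It maps to $\F(H')$, and it maps to $\F(H)$ by restricting and subtracting $\sum\ell_{jj'}\lambda_j\cdot\lambda_{j'}$.
The second map is an isomorphism on $\pi_r$ by Lemma \ref{choices}.
By Lemma \ref{local}, the integrals over $H'$ may be taken over $H$.
They are therefore obtained from those of $H$ by recoloring and cutting edges.
\end{proof}

Taking for $H$ a disc that misses the small forms, we see that $Z'$ vanishes on the summand $\pi_r\B(D^n)$.

\section{Evaluation}\label{eval}

\begin{thm}\label{all}
For every $r\ge2$ and every handlebody with a background, $Z:\pi_r(\K)\otimes\R\to H_r(\G)$ is an isomorphism.
\end{thm}

\begin{proof}
We use induction on $r$, for all handlebodies at once.
By Theorem \ref{FTW}, it suffices to prove surjectivity.
Since $Z$ kills $\pi_r\B(D^n)$, we may use all of $\pi_r\B(H)$ by Lemma \ref{split}.
Consider the statement
\[
 (*)_g\qquad H_r(\G)=\im Z+F^gH_r(\G)\quad\text{for all handlebodies and backgrounds.}
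\]
Lemma \ref{trees} proves $(*)_1$, and Lemma \ref{step} shows that $(*)_g$ implies $(*)_{g+1}$ for $g\ge1$.
By \eqref{degree}, $F^gH_r(\G)=0$ for large $g$.
\end{proof}

\begin{lem}\label{hopf}
In the situation of \S\ref{cycles}, there is a background for which the classes $Z(\alpha(w))$ project onto a spanning set of the homology of the trees with one hair of each color.
\end{lem}

\begin{proof}
Take all the $\lambda_i$ standard, and take layers $H^0\subset\dots\subset H^{2V+3}$ that are products in the handles.
Let $\mathcal H\to S^r$ be a family representing $\alpha(w)$, and put $U=H^{V+2}$.

Let $T$ be a rooted tree with hairs of non-zero colors.
Place its root at a point $x$ in the $U$-part of $\mathcal H$, and integrate over the other vertices.
This gives a form $\beta_T(x)$, with $\beta_T=\lambda_i$ when $T$ is a single hair.
The proofs of Lemma \ref{local}, using the layers outside $U$, and of Theorem \ref{cochain} give
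\begin{equation}\label{beta}
 d\beta_T=\beta_{\delta T}\pm\beta_{T_1}\cdots\beta_{T_c}.
\end{equation}
Here $\delta$ contracts the edges other than the root edge, and the $T_e$ are the branches at the vertex next to the root.

The free algebra on rooted trees with this differential is the bar--cobar Sullivan model of $\bigvee_{i\ge1}S^{k_i}$.
So the forms $\beta_T$ define a map $\Psi$ from the $U$-part of $\mathcal H$ to the real homotopy type of this wedge.
(Only trees with boundedly many vertices matter in the degrees considered.)
On the base fiber $\beta_T=0$ unless $T$ is a single hair, since products of standard forms vanish.
Thus on that fiber $\Psi$ is the collapse map to the wedge.

Let $\Lambda\cong S^{j_0}\subset\partial U$ be the boundary of a cocore of the $0$-th handle.
It is a longitude of the $0$-th component.
We claim that on $S^r\times\Lambda$ every $\beta_T$ has degree at least $a$ along $\Lambda$.

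For $x\in\Lambda$, there is an empty layer between $H^0$ and $x$.
If the root edge crosses it, the claim follows because $\omega$ is adapted.
Otherwise consider the outer component containing the root.
If no edge leaves it, it is all of $T$ and the integrand vanishes.
If an edge leaves it, the count in Lemma \ref{local} leaves degree at least $1+\sum_f(d_f-1)\ge a$ in $x$.
This proves the claim.

In particular $\Psi$ is constant on $S^r\vee\Lambda$, and it defines a homotopy class of degree $r+j_0$.
This class is $\pm w$.
Indeed, $\Lambda$ bounds a cocore in the base fiber on which $\Psi$ is constant.
Using this cocore, the inclusion of $S^r\times\Lambda$ differs from its collapse onto $S^r$ by an element of $\pi_{r+j_0}(H)$.
By the construction of $\alpha(w)$, that element becomes $\pm w$ when the $0$-th component is filled in.

Since $k_0>n-2a$, we have $j_0\le2a-2$.
So forms of degree at least $a$ along $\Lambda$ annihilate those of degree at least $a-1$.
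Thus the products in \eqref{beta} vanish on $S^r\times\Lambda$.
They still vanish during the linear homotopy from the $\beta_T$ to multiples of a volume form, since its primitives can be taken of degree at least $a-1$ along $\Lambda$.
For a combination $c$ of rooted trees with $\delta c=0$, it follows that
\[
 \langle c,w\rangle=\pm\int_{S^r\times\Lambda}\beta_c,
\]
where the left side is the pairing between Sullivan generators and homotopy groups.

Let $\hat c\in\D$ be obtained from $c$ by turning the root into a hair of color $0$.
By \eqref{beta}, Lemma \ref{local} and Stokes' formula,
\[
 \langle\hat c,Z(\alpha(w))\rangle=\pm\int\lambda_0\wedge d\beta_c
 =\pm\int_{S^r\times\partial U}\lambda_0\wedge\beta_c=\pm\langle c,w\rangle .
\]
The last step averages over the parallel copies of $\Lambda$.
The pairing on the right is perfect on the multilinear parts, and the lemma follows.
\end{proof}

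\begin{lem}\label{trees}
The statement $(*)_1$ holds.
\end{lem}

\begin{proof}
Let $H'$ be a handlebody with a background.
By Lemma \ref{defect}, it suffices to realize a trivalent tree $T$ of degree $r$ modulo $F^1$.
Let $H$ have one handle for each hair of $T$, with the background of Lemma \ref{hopf}.
Choose $\alpha\in\pi_r\B(H)\otimes\R$ such that the multilinear tree part of $Z(\alpha)$ is $T$ with all hairs distinguished.

For a set $J$ of handles of $H$, define an embedding $e_J:H\to\Int H'^0$ as follows.
Each handle in $J$ runs once through the handle of $H'$ of its color, parallel to the core.
The other handles lie in a ball that misses the small forms.

Apply Lemma \ref{nested} to $\sum_J(-1)^{|J|}(e_J)_*\alpha$.
Modulo $F^1$, only the trees of $Z(\alpha)$ containing every color survive.
By \eqref{degree} these contain each color exactly once, so the result is $\pm T$.
\end{proof}

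We now turn to the diagram of \S\ref{diagram}.
For $s\le s'$ there is a map $\F(H_s\subset M)\to\F(H_{s'}\subset M)$.
Changing $s_l$ from $0$ to $1$ forgets $\lambda_{p_l}$.
Changing $s_l$ from $0$ to $2$ adds $\lambda_{p_l}\cdot\lambda_{q_l}$ to $\omega$ and then forgets $\lambda_{p_l}$.
These maps form a strictly commutative $P$-diagram.

All the integrals may be taken over $M$, so they map this diagram strictly to a diagram of the spaces $G(I_s)$ and polynomial maps.
The linear parts form a diagram of complexes $\G_s=\G(I_s)$:
\begin{itemize}
\item the map $0\to1$ kills the graphs having a $p_l$-hair;
\item the map $0\to2$ joins all the $p_l$-hairs to distinct $q_l$-hairs, in all possible ways.
\end{itemize}
Let $\tau\G_s\subset\G_s$ be the subcomplex consisting of the cycles of degree two and all chains of higher degree.

\begin{lem}\label{cut}
Let $\gamma\in H_r(\G(I))$ have loop order $g\ge1$, where $r\ge2$, and let $N=g$.
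Regard $\gamma$ as a class of $\tau\G_{(2,\dots,2)}$.
Then $\gamma$ maps to zero in $\mathrm{hocolim}_P\,\tau\G_s$.
\end{lem}

\begin{proof}
We may assume that the colors of the hairs of $\gamma$ are fixed.
Let $r_0$ be the degree of the trivalent graphs with these hairs and this loop order.
By Lemma \ref{defect} we have $r_0\le r<r_0+g$.
Also $r_0\ge2$: this follows from $r_0=r$ if $g=1$, and from \eqref{degree} if $g\ge2$.

Let $\mathcal M$ be spanned by such graphs together with a set of marked edges whose removal leaves the graph connected.
Each mark has degree one.
The differential splits a vertex or erases a mark.

Filter $\mathcal M$ by the number of vertices.
For a fixed graph we obtain the augmented chain complex of the independent sets of its cographic matroid, which has rank $g$.
Its homology lies in the part with $g$ marks \cite{Bj}.
So $H_*(\mathcal M)$ vanishes below degree $r_0+g$, and $\gamma$ is a boundary in $\mathcal M$.

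The homotopy colimit is an iterated homotopy pushout.
It is thus the total complex $\bigoplus_s\tau\G_s[z(s)]$, where $z(s)$ is the number of zeros in $s$.
We map $\mathcal M$ into it.
Given a graph with $z$ marks, choose an injection from the marked edges to $\{1,\dots,N\}$ and a direction for each marked edge.
Cut the edge labeled $l$ into a $p_l$-hair and a $q_l$-hair.
Place the result in the summand where $s_l=0$ for the labels used and $s_l=2$ for the others.
Then average, with Koszul signs, over the $2^zN!/(N-z)!$ choices.

The maps $0\to1$ kill these graphs, and the maps $0\to2$ erase one mark.
The weights match because
\[
 \frac{(N-z)!}{N!}\,(N-z+1)=\frac{(N-z+1)!}{N!}.
\]
So we have a chain map.
Cutting preserves the degree of a graph, so its image consists of graphs of degree at least $r_0\ge2$.
Those of degree two are trivalent, and hence are cycles.
The map therefore lands in the truncated complexes, and it is the identity on unmarked graphs.
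\end{proof}

\begin{lem}\label{step}
Assume Theorem \ref{all} in degrees less than $r$, and assume $(*)_g$ for some $g\ge1$.
Then $(*)_{g+1}$ holds.
\end{lem}

\begin{proof}
Let $H'$ be a handlebody of type $(k_i)_{i\in I}$ with a background, and let $\gamma\in H_r(\G(I))$ have loop order $g$.
Form the diagram of \S\ref{diagram} with this type, with $N=g$, and with $V$ large.

We first pass from spaces to chain complexes.
Apply Quillen's functor \cite{Q} to the universal covers of the base components, and take the underlying chain complexes, graded so that their homology is $\pi_{\ge2}\otimes\mathbb Q$.
The universal cover of $G(I_s)$ is the nerve of the abelian $L_\infty$-algebra $\tau\G_s$, and the polynomial maps are $L_\infty$-morphisms.
The nerve is inverse to Quillen's functor \cite{Hi,Be}, so the complex we obtain from $G(I_s)$ is naturally $\tau\G_s$, with the linear parts as maps.
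After extending scalars to $\R$ we have, up to natural quasi-isomorphism, a map of $P$-diagrams
\[
 \Pi_s\longrightarrow\tau\G_s,\qquad H_*(\Pi_s)=\pi_{\ge2}\B(H_s)\otimes\R ,
\]
which induces $Z$ on homology.

The poset $P$ has an initial object, and there $Z$ kills $\pi_*\B(D^n)\otimes\R$.
So we may cone off this subspace, as a constant diagram, from all the $\Pi_s$ and still have a map to $\tau\G_s$.
Let $C_s$ be the mapping cone of the resulting map.
By Lemma \ref{split} and the induction hypothesis,
\[
 H_e(C_s)=0\quad(e<r),\qquad H_r(C_s)=Q_s:=H_r(\G_s)/\im Z .
\]
Hence $H_r(\mathrm{hocolim}_P\,C_s)=\mathrm{colim}_P\,Q_s$.
By Lemma \ref{cut}, $\gamma$ is zero in this colimit.

Put $Q'=H_r(\G(I))/(\im Z'+F^{g+1})$, where $Z'$ is the map for $H'$.
By $(*)_g$, each $Q_s$ is generated by $F^gH_r(\G_s)$.
On this subspace, define $\psi_s$ with values in $Q'$ by discarding the graphs that have a hair of color outside $I$.

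We check that $\psi_s$ factors through $Q_s$.
Embed $H_s$ in $\Int H'^0$ so that the handles indexed by $I$ are parallel to those of $H'$, and the other handles lie in a ball.
Suppose $Z(\alpha)\in F^g$ for some $\alpha\in\pi_r\B(H_s)\otimes\R$.
By Lemma \ref{nested}, discarding those graphs from $Z(\alpha)$ gives $Z'(e_*\alpha)$ modulo $F^{g+1}$.
Thus $\psi_s(Z(\alpha))=0$.

The $\psi_s$ are compatible with the maps of the diagram, because joining hairs sends $F^g$ into $F^{g+1}$.
So they define a map $\mathrm{colim}_P\,Q_s\to Q'$, which takes $\gamma$ to its own class.
Therefore $\gamma\in\im Z'+F^{g+1}$.
Together with $(*)_g$ this gives $(*)_{g+1}$.
\end{proof}

\begin{rem}
The restrictions on the dimensions come from two places.
The inequality $k_i\le b$ is needed for the existence of adapted propagators and for Lemma \ref{choices}.
The inequality $k_i>n-2a$ is needed for the count in Lemma \ref{local}.
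We make no claim for $j<n/2-1$, for codimension three with $n$ even, for $n=6$, or for codimension two.
Nor have we compared our classes with those of \cite{Yo}.\qed
\end{rem}

\end{document}
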